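# Generic Abelian Varieties over $\mathbb{Z}[\frac12]$

Claude

*Autonomous unpublished manuscript*

### Abstract

For every $g\ge1$ we exhibit a hyperelliptic curve of genus $g$ over $\mathbb{Q}$, with good reduction outside $2$, whose Jacobian has endomorphism ring $\mathbb{Z}$ and open Galois image in $\mathrm{GSp}_{2g}(\widehat{\mathbb{Z}})$. The $2$-adic image contains a principal congruence subgroup of $\mathrm{Sp}_{2g}(\mathbb{Z}_2)$ whose level is independent of $g$. The results are unconditional. By the theorem of Fontaine and Abrashkin, the set of bad primes cannot be made smaller.

## 1 Introduction.

By an Abelian variety over $\mathbb{Z}[1/N]$ we mean one over $\mathbb{Q}$ with good reduction outside $N$. Fontaine [7] and Abrashkin [1] showed that there are no non-zero examples when $N=1$. Brumer–Kramer [4], Schoof [13] and, under GRH, Calegari [6] showed that there are no non-zero semistable examples when $N\in\{2,3,5,6,7,10,13\}$.

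Once semistability is dropped, examples exist for every $N>1$. The familiar ones of large dimension come from modular curves, Fermat curves and restriction of scalars, and they all have many endomorphisms. One may ask whether this is forced: does restricting the bad primes constrain an Abelian variety of large dimension to be special?

Call a principally polarized Abelian variety $A/\mathbb{Q}$ of dimension $g$ *generic* if the image of Galois is open in $\mathrm{GSp}_{2g}(\widehat{\mathbb{Z}})$. This implies $\mathrm{End}(A_{\overline{\mathbb{Q}}})=\mathbb{Z}$. In this paper we show that generic Abelian varieties of every dimension exist over $\mathbb{Z}[\frac12]$. We know of no earlier result of this kind over $\mathbb{Z}[1/N]$ for any fixed $N$.

By Faltings' theorem there are only finitely many candidates in each dimension, so Hilbert irreducibility is of no use. The two usual tools for treating an individual variety are the following ([16], [9]).

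**Theorem 1.1 (Zarhin)** *If $f\in\mathbb{Q}[x]$ is separable of degree $d\ge5$ with Galois group $S_d$ or $A_d$, then the Jacobian of $y^2=f(x)$ has geometric endomorphism ring $\mathbb{Z}$.*

**Theorem 1.2 (Hall)** *Let $A/\mathbb{Q}$ be principally polarized of dimension $g$, with geometric endomorphism ring $\mathbb{Z}$ and with semistable reduction of toric rank one at some prime. Then $\mathrm{Gal}(\mathbb{Q}(A[\ell])/\mathbb{Q})=\mathrm{GSp}_{2g}(\mathbb{F}_\ell)$ for all large $\ell$.*

To use the first over $\mathbb{Z}[\frac12]$, one would need $S_d$ or $A_d$ extensions unramified outside $2$ for arbitrarily large $d$, and these are not known to exist. Applications of the second, such as that of Anni–Dokchitser [3], obtain transvections from auxiliary odd primes of bad reduction. So does Yelton's work on $2$-adic images [15]. We have no such primes.

We take instead a polynomial $f$ whose roots are roots of unity of $2$-power order. The image of Galois modulo $2$ is then a small Abelian group. The image modulo $4$ is governed by cyclotomic units, and can be written down exactly. We show that its commutators generate everything. That circular units control the Galois action on pro-$\ell$ covers of the line is a theme of Anderson–Ihara [2]. Passing from one congruence subgroup to the next by commutators is a standard device, used for instance in [11] and [15].

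### 1.1 Notation.

Write $2g=\sum_{j\in J}2^j$ in binary, so that $0\notin J$, and put
$$f_g(x)=(x-1)\prod_{j\in J}\bigl(x^{2^j}+1\bigr).$$
Let $A=A_g$ be the Jacobian of $y^2=f_g(x)$, and let $n=2^{\max J}$. The polynomial $f_g$ has degree $2g+1$ and divides $x^{2n}-1$. Hence the curve has genus $g$ and good reduction outside $2$.

Let $\zeta$ be a primitive $2n$-th root of unity, $i=\zeta^{n/2}$, and $L=\mathbb{Q}(\zeta)$. The set of roots of $f_g$ is $\Omega=T\sqcup S$, where $T$ consists of the primitive $2n$-th roots of unity and $S\subset\mu_n$. We have $1\in S$ and $-1\notin S$. The set $S\setminus\{1\}$ is stable under negation and inversion.

Let $\rho$ be the Galois representation on the $2$-adic Tate module $\mathbb{T}$ of $A$. Let $\Gamma(2^m)$ be the kernel of reduction modulo $2^m$ on $\mathrm{Sp}(\mathbb{T})$. Let $V=A[2]$, with Weil pairing $\langle\ ,\ \rangle$ valued in $\mathbb{F}_2$. The Lie algebra $\mathfrak{sp}(V)$ consists of the self-adjoint operators on $V$. For $x,y\in V$ define elements of it by
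$$N_x(v)=\langle v,x\rangle x,\qquad (x\wedge y)(v)=\langle v,x\rangle y+\langle v,y\rangle x .$$
The $N_x$ span $\mathfrak{sp}(V)$, and the second formula embeds $\Lambda^2V$ in it. For $X\in\mathfrak{sp}(V)$,
$$[X,N_x]=x\wedge Xx,\qquad [X,x\wedge y]=Xx\wedge y+x\wedge Xy. \tag{1}$$
For a non-degenerate subspace $U\subseteq V$, let $\mathfrak{s}(U)$ be the kernel of the map $\Lambda^2U\to\mathbb{F}_2$ given by the pairing. It is spanned by the $x\wedge y$ with $x,y\in U$ and $\langle x,y\rangle=0$.

## 2 The Image of Galois.

### 2.1 Preliminaries.

For $a\in\Omega$ let $P_a\in V$ be the class of $(a,0)-\infty$. Then $\sum P_a=0$, and $\langle P_a,P_b\rangle=1$ for $a\ne b$. The map $v\mapsto\sum v(a)P_a$ identifies $V$ with the space of functions $v:\Omega\to\mathbb{F}_2$ of sum zero. The Weil pairing becomes the dot product, and $v(a)=\langle v,P_a\rangle$. We write $e_a$ and $1_Y$ for the characteristic functions of a point $a$ and a subset $Y$.

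An element $\sigma\in\mathrm{Gal}(\overline{\mathbb{Q}}/L)$ acts trivially on $V$, so $(\rho(\sigma)-1)/2$ induces an operator $M$ on $V$. It also determines a homomorphism $\psi:L^\times\to\mathbb{F}_2$ by $\sigma\sqrt\alpha=(-1)^{\psi(\alpha)}\sqrt\alpha$. By Kummer theory every homomorphism $\psi$ occurs. Since $i\in L$, we have $\psi(-1)=0$.

The usual description of the $2$-descent map (Schaefer [12]), applied to the point $P_b$, reads as follows.

**Theorem 2.1** *If $a\neq b$ lie in $\Omega$ and $2Q=P_b$, then $\langle\sigma Q-Q,P_a\rangle=\psi(b-a)$.*

Here $\sigma Q-Q=MP_b$. The value of $\langle MP_a,P_a\rangle$ is then determined by the relation $\sum P_b=0$, and we obtain
$$(Mv)(a)=\sum_{b\in\Omega,\ b\ne a}\psi(a-b)\bigl(v(a)+v(b)\bigr). \tag{2}$$
We use (2) to define $M$ on all of $\mathbb{F}_2^\Omega$. It is self-adjoint, kills the constants, and has image in $V$. Let $\mathcal{M}$ be the set of all these operators.

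Let $H=\rho(\mathrm{Gal}(\overline{\mathbb{Q}}/L))\cap\mathrm{Sp}(\mathbb{T})$. For $m\ge2$ put
$$\mathfrak{g}_m=\{(h-1)/2^m \bmod 2\ :\ h\in H\cap\Gamma(2^m)\}.$$
This is a subspace of $\mathfrak{sp}(V)$.

**Lemma 2.1** *We have $\mathfrak{g}_m\subseteq\mathfrak{g}_{m+1}$, and*
$$[\mathcal{M},\mathcal{M}]\subseteq\mathfrak{g}_2,\qquad[\mathcal{M},\mathfrak{g}_m]\subseteq\mathfrak{g}_{m+1},\qquad[\mathfrak{g}_m,\mathfrak{g}_r]\subseteq\mathfrak{g}_{m+r}.$$

**Proof.** The first inclusion comes from squaring. For the others, commutators of similitudes are symplectic, and for $h=1+2^m\xi$ and $h'=1+2^r\xi'$ with $m,r\geq1$ one has
$$hh'h^{-1}h'^{-1}=1+2^{m+r}[\xi,\xi']\,h^{-1}h'^{-1}. \tag{3}$$
$\square$

We write $\mathfrak{g}_*$ for $\mathfrak{g}_m$ with $m$ an absolute constant, which may increase from one occurrence to the next. Taking linear spans does not increase $m$. Only nested brackets do, and their depth will always be bounded independently of $g$.

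Call an operator *admissible* if it lies in the span of $\mathfrak{g}_*$, the elements of $\mathcal{M}$, and their squares. In characteristic $2$ we have $\mathrm{ad}(M^2)=(\mathrm{ad}\,M)^2$. So by Lemma 2.1, *the bracket of two admissible operators lies in $\mathfrak{g}_*$.*

### 2.2 Results.

**Theorem 2.2** *There is an absolute constant $m$ such that, for every $g\geq1$, the image of $\mathrm{Gal}(\overline{\mathbb{Q}}/\mathbb{Q})$ on the $2$-adic Tate module of $A_g$ contains $\Gamma(2^m)$.*

**Corollary 2.1** *For every $g\ge1$, $A_g$ is a generic Abelian variety of dimension $g$ over $\mathbb{Z}[\frac12]$. Its geometric endomorphism ring is $\mathbb{Z}$, and its Mumford–Tate group is $\mathrm{GSp}_{2g}$.*

**Proof.** The similitude character of $\rho$ is the cyclotomic character, so the image of $\rho$ is open in $\mathrm{GSp}_{2g}(\mathbb{Z}_2)$. A geometric endomorphism commutes with an open subgroup of this image, and is therefore scalar.

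By Deligne's theorem, an open subgroup of the image lies in the Mumford–Tate group. So this group is $\mathrm{GSp}_{2g}$, and the Mumford–Tate conjecture holds for $A_g$ at the prime $2$.

Cadoret and Moonen ([5], Theorem A and the remark following it) prove that if this conjecture holds at one prime, and the Hodge cocharacter generates the algebraic fundamental group of the Mumford–Tate group, then the adelic image is open in that group. The second condition holds here because $\mathrm{Sp}_{2g}$ is simply connected and the Hodge cocharacter splits the similitude character. $\square$

**Corollary 2.2** *Let $g\geq 1$.*

1. *There is a representation $\mathrm{Gal}(\overline{\mathbb{Q}}/\mathbb{Q})\to\mathrm{GSp}_{2g}(\mathbb{Z}_2)$ with open image which comes from geometry and is ramified at only one finite prime.*
2. *For all but finitely many primes $\ell$, the group $\mathrm{GSp}_{2g}(\mathbb{F}_\ell)$ is the Galois group of an extension of $\mathbb{Q}$ unramified outside $2$, $\ell$ and $\infty$.*

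For these, take $\rho$ and $\mathbb{Q}(A_g[\ell])$. Representations with large image ramified at a single odd prime were constructed by Greenberg [8] and Ray [11] by non-geometric methods. The geometric constructions of Katz [10] allow further ramification.

**Remark.** By [4] and [13], no $A_g$ is semistable at $2$. We do not know whether Corollary 2.1 has an analogue over $\mathbb{Z}[1/N]$ for odd $N>1$.

The arithmetic input to Theorem 2.2 is the next statement. It is proved in section 3 for $g\ge4$ and in section 4 for $g=2,3$.

**Theorem 2.3** *Let $g\ge2$. There is a non-degenerate subspace $U\subseteq V$ of dimension $4$ such that:*

1. *The orthogonal projector $E$ onto $U$ is admissible.*
2. *$\mathfrak{s}(U)\subseteq\mathfrak{g}_*$.*
3. *$V$ is spanned by the vectors $M_1\cdots M_rx$ with $x\in U$, $M_j\in\mathcal{M}$ and $0\le r\le15$.*

For the rest of section 2 we take $g\ge2$ and deduce Theorem 2.2 from Theorem 2.3.

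### 2.3 Construction of Alternating Operators.

**Lemma 2.2** *Suppose that $\sum x_j\wedge y_j\in\mathfrak{g}_*$, where the $x_j\in U$ are independent and $y_j\in U^\perp$. Then $U\wedge y_j\subseteq\mathfrak{g}_*$ for each $j$.*

**Proof.** For $s\in\mathfrak{s}(U)$, the map $\mathrm{ad}\,s$ acts on $U\wedge U^\perp\simeq U\otimes U^\perp$ as $s\otimes1$. So it is enough to show that products of four elements of $\mathfrak{s}(U)$ span $\mathrm{End}(U)$.

Given $x\in U$, choose $a,b\in U$ orthogonal to $x$ with $\langle a,b\rangle=1$. Then $(x\wedge a)(x\wedge b)=N_x$. If $\langle x,x'\rangle=1$, then $N_xN_{x'}$ is the operator $v\mapsto\langle v,x'\rangle x$. These operators span $\mathrm{End}(U)$. $\square$

**Lemma 2.3** $\mathfrak{s}(V)\subseteq\mathfrak{g}_*$.

**Proof.** Put $V_0=U$ and $V_{r+1}=V_r+\sum_{M\in\mathcal{M}}MV_r$. Write $V_r=U\oplus Y_r$ with $Y_r\subseteq U^\perp$. We show by induction on $r\le15$ that $U\wedge Y_r\subseteq\mathfrak{g}_*$.

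The space $Y_{r+1}$ is spanned by $Y_r$ and the vectors $(1+E)Mx$ and $(1+E)My$, where $x\in U$ and $y\in Y_r$. If $x_j$ and $x_j^*$ are dual bases of $U$, then
$$[E,M]=\sum_j x_j^*\wedge(1+E)Mx_j .$$
This lies in $\mathfrak{g}_*$, so Lemma 2.2 handles the vectors of the first kind. For those of the second kind, (1) gives
$$[E,[M,x\wedge y]]=EMx\wedge y+x\wedge(1+E)My .$$
By induction, the left side and the first term on the right lie in $\mathfrak{g}_*$, and hence so does the last term.

Taking $r=15$ gives $U\wedge U^\perp\subseteq\mathfrak{g}_*$. For $x,x'\in U$ and $y,y'\in U^\perp$ we have
$$[x\wedge y,\,x'\wedge y']=\langle x,x'\rangle\,y\wedge y'+\langle y,y'\rangle\,x\wedge x'. \tag{4}$$
These elements, together with $\mathfrak{s}(U)$ and $U\wedge U^\perp$, span $\mathfrak{s}(V)$. $\square$

### 2.4 Construction of Rank One Operators.

Brackets modulo $2$ are alternating, so they cannot produce the $N_x$. We obtain these by computing one commutator to higher precision.

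For $x,y\in\mathbb{T}$ let $x\cdot y\in\mathfrak{sp}(\mathbb{T})$ be the operator $v\mapsto\langle v,x\rangle y+\langle v,y\rangle x$. It reduces to $x\wedge y$ modulo $2$. Let $x\in\mathbb{T}$ be primitive, and choose $y,y'\in\mathbb{T}$ orthogonal to $x$ with $\langle y',y\rangle=1$. Then $[x\cdot y,x\cdot y']=2N_x$.

By Lemma 2.3 there is an absolute constant $m\ge2$ with $\mathfrak{s}(V)\subseteq\mathfrak{g}_m$. So $H$ contains elements $h=1+2^m\xi$ and $h'=1+2^m\xi'$ with
$$\xi=x\cdot y+2\eta,\qquad\xi'=x\cdot y'+2\eta'.$$
Since $h$ and $h'$ are symplectic and $m\geq2$, the reductions of $\eta$ and $\eta'$ lie in $\mathfrak{sp}(V)$. Now
$$[\xi,\xi']\equiv2\bigl(N_x+[\eta,x\cdot y']+[x\cdot y,\eta']\bigr)\pmod 4 .$$
By (1), the last two brackets reduce to elements of $\mathfrak{s}(V)$. It follows from (3) that the reduction of $N_x$ lies in $\mathfrak{g}_{2m+1}$.

Hence $\mathfrak{g}_r=\mathfrak{sp}(V)$ for all $r\ge2m+1$. As $H$ is closed, successive approximation gives $H\supseteq\Gamma(2^{2m+1})$. For $g\geq2$, it remains only to prove Theorem 2.3.

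## 3 Cyclotomic Units.

In this section $g\ge2$, so $n\ge4$. We first determine which homomorphisms $\psi$ are available. The following is a form of a classical result of Weber.

**Lemma 3.1** *Let $\epsilon\in\mathbb{F}_2$, and let $u:T\to\mathbb{F}_2$ satisfy $u(1/x)=u(x)+\epsilon$. There is a homomorphism $\psi:L^\times\to\mathbb{F}_2$ with $\psi(x)=\epsilon$ and $\psi(1-x)=u(x)$ for all $x\in T$.*

**Proof.** Let $T^+$ be a set of representatives for $T$ modulo inversion. Since $1-1/x=-(1-x)/x$, we must show that $\zeta$ and the $1-x$ with $x\in T^+$ are independent modulo squares. The element $\zeta$ is not a square. So it suffices to prove that the $1-x$ are independent in $L^\times/\mu_{2n}L^{\times2}$.

They are the translates of $1-\zeta$ under the $2$-group $G=\mathrm{Gal}(L/\mathbb{Q})/\{\pm1\}$. Every non-zero ideal of $\mathbb{F}_2[G]$ contains the sum of the elements of $G$. Hence any relation among them would force $\pi=\prod_{x\in T^+}(1-x)$ to lie in $\mu_{2n}L^{\times2}$.

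But $\pi^2$ is $2$ times a root of unity. So $2$ would be a fourth power in a cyclotomic field. This is impossible, because $\mathbb{Q}(2^{1/4})$ is not Galois over $\mathbb{Q}$. $\square$

Given $\psi$, extend $u$ to $\mu_{2n}$ by $u(\xi)=\psi(1-\xi)$ for $\xi\neq1$, and $u(1)=0$. Then
$$\psi(a-b)=\psi(b)+u(a/b)\quad(a\neq b),\qquad u(\xi^2)=u(\xi)+u(-\xi)\quad(\xi\ne\pm1), \tag{5}$$
and $\psi$ vanishes on $\mu_n$. Thus $\epsilon$ and $u|_T$ determine the operator (2).

An *orbit* will mean a subset $o=\{\pm c,\pm1/c\}$ of $T$. There are $n/4$ orbits, each with four elements, and we write $z_o=1_o$. Let $D=\{x\in T:x^{n/2}=i\}$. This set is stable under negation, and inversion exchanges it with $T\setminus D$. We use three kinds of elements of $\mathcal{M}$:

| Operator | $\epsilon$ | $u$ on $T$ |
|---|---|---|
| $M_c$, for $c\in T$ | $0$ | $e_c+e_{1/c}$ |
| $M_o$, for an orbit $o$ | $0$ | $z_o$ |
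| $M_D$ | $1$ | $1_D$ |

### 3.1 Projectors.

Call $v\in V$ *balanced* if $v(1)=0$ and $v(-a)=v(a)$ for all $a\neq1$. Let $R$ be the space of balanced functions supported on $S$.

Suppose that $u(-x)=u(x)$ on $T$, as is the case for $M_o$ and $M_D$. Then $u$ vanishes on $\mu_n$ by (5). For $x\in T$ and $b\in S$, formula (2) becomes
$$Me_x=\epsilon1_T+u(x)e_x+\sum_{b\in S}u(x/b)e_b,\qquad Me_b=\sum_{x\in T}u(x/b)e_x. \tag{6}$$
In the coefficient of $e_x$, the contributions of $b$ and $-b$ have cancelled for $b\ne1$.

It follows that $M$ kills $R$, and acts on balanced functions supported on $T$ as multiplication by $u$. Moreover
$$M(e_x+e_1)\equiv u(x)(e_x+e_1)+u|_T+\epsilon1_T\pmod R. \tag{7}$$

For $x$ in an orbit $o$, put $w_x=M_oe_x\in V$. By (6), for all $x,y\in T$,
$$w_x\equiv e_x+e_1 \pmod R,\qquad w_x+w_{-x}=e_x+e_{-x},\qquad\langle w_x,w_y\rangle=1+\delta_{xy}.$$
Let $U_o$ be the span of the four $w_x$ with $x\in o$. Their sum is $z_o$, and their Gram matrix is its own inverse. So $U_o$ is non-degenerate of dimension $4$, with orthogonal projector
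$$E_ov=\sum_{x\in o}\langle v,w_x\rangle(w_x+z_o). \tag{8}$$
If $v$ is balanced, then $\langle v,w_x\rangle=v(x)$, and $E_ov$ is the restriction of $v$ to $o$.

**Lemma 3.2** *We have $E_o=M_o^2$, so $E_o$ is admissible. If $o\ne o'$, then $E_{o'}w_x=z_{o'}$ for $x\in o$, and $z_o\wedge z_{o'}\in\mathfrak{g}_*$.*

**Proof.** For $x\in o$ we have $M_ow_x=M_o(e_x+e_1)=w_x+z_o$, and $M_oz_o=z_o$. So $M_o^2$ is the identity on $U_o$, and $M_o^2e_x\in U_o$.

For $y\in T\setminus o$ we have $M_oe_y\in R$, so $M_o^2e_y=0$. For $b\in S$, the function $M_o^2e_b$ is balanced and supported on $o$, so it lies in $U_o$. Thus $M_o^2$ is a self-adjoint idempotent with image $U_o$, and it equals $E_o$.

Formula (8) gives $E_{o'}w_x=z_{o'}$. Since $\langle w_x,z_o\rangle=1$, we get $E_{o'}E_ov=\langle v,z_o\rangle z_{o'}$ for all $v\in V$. Hence $z_o\wedge z_{o'}=[E_o,E_{o'}]\in\mathfrak{g}_*$. $\square$

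Any $U_o$ will serve as the space $U$ of Theorem 2.3, and we have just proved part 1. The next lemma recovers all of $U_o$ from the single vector $z_o$. Let $K$ be the admissible operator $M_D+M_D^2$.

**Lemma 3.3** *Let $o$ be an orbit and $c\in o\cap D$. Put $z=z_o$, $t=w_c+w_{1/c}$ and $p=e_{1/c}+e_{-1/c}$.*

1. *For every $d\in T$, the vector $M_dz$ is orthogonal to all the $z_{o'}$. If $d\notin o$, then $E_oM_dz\in\mathbb{F}_2z$. Also $E_oM_cz\in t+\mathbb{F}_2z$.*
2. *$Kz=0$, the vector $Kt$ is balanced, and $E_oKt=p$.*
3. *$\langle t,p\rangle=1$, and $z,\ t,\ p,\ E_oM_cp$ form a basis of $U_o$.*

**Proof.** For $M_d$ we have $\psi(a-b)=u(a/b)$, and $u(1/\xi)=u(\xi)$ on all of $\mu_{2n}$. Separating the term $b=1$ in (2) gives
$$(M_dz)(a)=z(a)u(a)+\beta(a),\qquad\beta(a)=\sum_{b\in o}u(a/b)+z(a)\sum_{b\in\Omega\setminus\{1\}}u(a/b).$$
Both ranges of summation are stable under negation and inversion, and $\beta(1)=0$. So $\beta$ is balanced and constant on $o$, whence $E_o\beta\in\mathbb{F}_2z$. The remaining term is $0$ if $d\notin o$, and is $e_d+e_{1/d}\equiv w_d+w_{1/d}$ modulo $R$ if $d\in o$. Part 1 follows.

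On balanced functions supported on $T$, the operator $M_D$ is multiplication by $1_D$, so $Kz=0$. By (7), modulo $R$,
$$M_Dt\equiv e_c+e_1,\qquad M_D^2t\equiv e_c+e_1+1_{T\setminus D}.$$
So $Kt\equiv1_{T\setminus D}$, whose restriction to $o$ is $p$. This proves part 2.

Directly, $\langle t,p\rangle=1$ and $\langle t,z\rangle=\langle p,z\rangle=0$. So $z,t,p$ are independent and orthogonal to $z$. On the other hand, part 1 gives
$$\langle E_oM_cp,z\rangle=\langle p,E_oM_cz\rangle=1.$$
This proves part 3. $\square$

### 3.2 Two Orbits.

Here we prove part 2 of Theorem 2.3 for $g\ge4$. Then $n\ge8$, so there are distinct orbits $o$ and $o'$. Let $c,z,t,p$ and $c',z',t',p'$ be as in Lemma 3.3, and put $U=U_o$ and $E=E_o$.

The spaces $U$ and $U_{o'}$ are not orthogonal, so we adjust the second. Let $U'$ be spanned by the $w_y+z$ with $y\in o'$. These vectors are orthogonal to $U$, and have the same Gram matrix and the same sum as the $w_y$. The space $U'$ contains $z'$, $t'$ and $p'$. By the analogue of (8), its orthogonal projector is
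$$F=E_{o'}+z\wedge z'.$$
Thus $F$ is admissible, and it agrees with $E_{o'}$ on vectors orthogonal to $z$ and $z'$.

Let $X$ be admissible, $x\in U$ and $y\in U'$. If $x\wedge y\in\mathfrak{g}_*$, then by (1)
$$EXx\wedge y+x\wedge FXy=[E,[F,[X,x\wedge y]]]\in\mathfrak{g}_*. \tag{9}$$

We start from $z\wedge z'\in\mathfrak{g}_*$. For $X=M_c$ and $X=K$, Lemma 3.3 applied to $o'$ shows that $FXz'\in\mathbb{F}_2z'$. Use (9) with $y=z'$ and with $X=M_c,K,M_c$ in turn. This puts $t\wedge z'$, $p\wedge z'$ and $EM_cp\wedge z'$ in $\mathfrak{g}_*$. Hence $U\wedge z'\subseteq\mathfrak{g}_*$.

Next, (9) with $y=z'$ and $X=M_{c'}$ gives $U\wedge t'\subseteq\mathfrak{g}_*$. Then (9) with $y=t'$ and $X=K$ gives $U\wedge p'\subseteq\mathfrak{g}_*$. For orthogonal $x,x'\in U$, formula (4) now yields
$$x\wedge x'=[x\wedge t',\,x'\wedge p']\in\mathfrak{g}_* .$$
So $\mathfrak{s}(U)\subseteq\mathfrak{g}_*$.

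### 3.3 $U$ Generates $V$.

We prove part 3 of Theorem 2.3, still assuming $g\ge4$. Let $W$ be the span of all the $w_x$.

For each orbit $o'\ne o$ we have $z_{o'}=M_{o'}^2w_c$. Lemma 3.3 then produces a basis of $U_{o'}$ in three steps, which use words in $\mathcal{M}$ of lengths at most $3$, $4$ and $3$. So $W$ lies in the span of the images of $U$ under words of length at most $12$.

A vector orthogonal to $W$ is orthogonal to each $e_x+e_{-x}$ with $x\in T$, and so is invariant under negation on $T$. Since the operators in $\mathcal{M}$ are self-adjoint, part 3 follows from the next lemma.

**Lemma 3.4** *Let $v\in V$. Suppose that $M_1\cdots M_rv$ is invariant under negation on $T$ for all $M_j\in\mathcal{M}$ and $0\le r\le3$. Then $v=0$.*

**Proof.** Functions on $\Omega$ are extended by zero to $\mu_{2n}$. For $x,c\in T$ and any function $h$, formula (2) for $M_c$ reads
$$(M_ch)(x)=h(xc)+h(x/c)+u(x)h(x)+\sum_{y\in T}u(x/y)h(y)+h(x)\sum_{y\in\Omega\setminus\{1\}}u(x/y). \tag{10}$$

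**Sub-lemma 1** *If $h$ and all the $M_ch$ are invariant under negation on $T$, then $h$ is constant on $T$.*

Put $\Delta(b)=h(b)+h(-b)$ for $b\in\mu_n$. Add (10) at $x$ and at $-x$. The two sums cancel, leaving
$$\Delta(xc)+\Delta(x/c)=\begin{cases}h(x)&\text{if }x\in\{\pm c,\pm1/c\},\\0&\text{otherwise.}\end{cases}$$
Let $\xi$ be a generator of $\mu_n$. Since $n\ge8$, so is $\xi/i$. Choose $c\in T$ with $c^2=\xi/i$, and take $x=ic$. Then $xc=\xi$ and $x/c=i$ are different from $\pm1$, so $\Delta(\xi)=\Delta(i)$. Now let $x\in T$ be arbitrary and take $c=x$. This gives $h(x)=\Delta(x^2)+\Delta(1)=\Delta(i)+\Delta(1)$, which is independent of $x$.

**Sub-lemma 2** *Fix $c\in T$. If $h\in V$ and $M_ch$ are both constant on $T$, then $h$ is either zero or the characteristic function of the non-squares in $\mu_n$. In particular $h$ vanishes on $T$.*

Choose $\kappa\in\mathbb{F}_2$ so that $h'=h+\kappa1_\Omega$ vanishes on $T$. Since $M_ch'=M_ch$, formula (10) shows that $h'(bc^2)+h'(b)$ is independent of $b\in\mu_n$. Hence $h'(bc^4)=h'(b)$, and $h'$ is constant on the squares and on the non-squares of $\mu_n$.

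The element $-1$ is a square and is not in $\Omega$, so $h'$ vanishes on the squares. The number of non-squares is even, so $h'$ has sum zero. So does $h$, and $|\Omega|$ is odd. Therefore $\kappa=0$.

We return to the lemma. By Sub-lemma 1, the functions $v$, $M_cv$ and $M_c^2v$ are constant on $T$. By Sub-lemma 2, both $v$ and $M_cv$ vanish on $T$. If $v$ were the characteristic function of the non-squares, then (10) would give $(M_cv)(x)=1$ for $x\in T$. So $v=0$. $\square$

This proves Theorem 2.3 for $g\ge4$.

## 4 $g\le3$.

For $g=1$ the curve $y^2=(x-1)(x^2+1)$ has $j$-invariant $128$. This is not one of the thirteen rational CM invariants, so the Galois image is open by Serre [14]. A single curve does not affect the existence of the constant in Theorem 2.2.

Now let $g=2$ or $3$. Then $n=4$ and $T$ is a single orbit $o$, so sections 3.2 and 3.3 do not apply. We check parts 2 and 3 of Theorem 2.3 by hand. Put $U=U_o$, $E=E_o$ and $z=z_o$. Here $w_x=e_x+1_S$. So $U^\perp$ consists of the elements of $V$ which vanish on $T$, and $Ev=\sum_{x\in T}v(x)w_x$.

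Suppose that $v$ is orthogonal to $U+M_\zeta U$. Then $v$ and $M_\zeta v$ vanish on $T$, so $v$ is constant on $\mu_4$ by (10). Since $v(-1)=0$, we get $v=0$. This proves part 3.

For part 2, note that $M_o$ kills $U^\perp$ and equals $1+N_z$ on $U$. So $N_z=M_o+M_o^2$ is admissible. For $M\in\mathcal{M}$, the operator
$$M^\flat=M+[E,M]=EME+(1+E)M(1+E)$$
is also admissible, and it preserves $U$ and $U^\perp$.

Let $Q=M_D^\flat$, which vanishes on $U^\perp$ by (6). Let $P=M_\zeta^\flat$ if $g=2$, and $P=M_{-\zeta}^\flat$ if $g=3$. By (5), $\psi(\zeta^j-\zeta^k)=1$ exactly when $j-k\equiv\pm1,\pm2 \pmod 8$ for $M_\zeta$, and exactly when $j-k\equiv\pm2,\pm3\pmod 8$ for $M_{-\zeta}$.

Put
$$a=w_\zeta,\qquad p=w_{\zeta^3}+w_{\zeta^7},\qquad q=w_{\zeta^3}+w_{\zeta^5}.$$
Then $(a,z)$ and $(p,q)$ are orthogonal hyperbolic pairs spanning $U$. For both values of $g$, formula (2) gives:

| $v$ | $a$ | $z$ | $p$ | $q$ |
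|---|---|---|---|---|
| $Pv$ | $a+z+p+q$ | $z+q$ | $a+z+q$ | $z$ |
| $Qv$ | $a+p$ | $z+p$ | $0$ | $a+z+p$ |

The bracket $[P,Q]$ kills $a$, $z$ and $U^\perp$, and fixes $p$ and $q$. Together with (1), this shows that $\mathfrak{g}_*$ contains
$$[P,Q]=p\wedge q,\qquad[P,N_z]=z\wedge q,\qquad[Q,N_z]=z\wedge p.$$
Modulo these three elements,
$$[Q,z\wedge q]\equiv a\wedge z,\qquad[Q,p\wedge q]\equiv a\wedge p,\qquad[P,p\wedge q]\equiv a\wedge q.$$
Hence $\Lambda^2U\subseteq\mathfrak{g}_*$. This finishes the proof of Theorem 2.3, and with it that of Theorem 2.2. $\square$
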